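# Linear-Time Canonization of Graphs of Bounded Treewidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Isomorphism of trees and of planar graphs has been decidable in linear time since the 1970s. For graphs of treewidth $k$, Lokshtanov, Pilipczuk, Pilipczuk, and Saurabh [SIAM J. Comput. 2017] gave an algorithm with running time $2^{O(k^5\log k)}n^5$. In this paper, we make the dependence on $n$ linear.

We give a deterministic algorithm that computes a canonical labeling of an $n$-vertex graph of treewidth at most $k$ in time $f(k)\cdot n$, for a computable function $f$. It halves the graph repeatedly by a form of protrusion replacement that commutes with isomorphisms and keeps the treewidth at most $k$.

Our main technical contribution is to show that this process can get stuck only on highly symmetric graphs. A connected graph of bounded degree and bounded treewidth that has few isomorphism types of large balls has only boundedly many orbits.

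## 1 Introduction

A *canonization algorithm* orders the vertices of its input so that isomorphic graphs become equal when their vertices are renamed by their positions. Such an algorithm decides isomorphism. It also allows graphs to be sorted and stored up to isomorphism.

Graphs of bounded treewidth are a standard setting for linear-time algorithms. An optimal tree decomposition can be found in linear time [Bod96], and so can the truth value of any fixed sentence of monadic second-order logic [Cou90]. Isomorphism has been an exception, because tree decompositions of isomorphic graphs need not resemble each other. We remove this exception.

**Theorem 1.1.** *There are a computable function $f$ and a deterministic algorithm that, given an $n$-vertex graph $G$ and an integer $k$, in time $f(k)\cdot n$ either reports that $\mathsf{tw}(G)>k$ or outputs a canonical order of $V(G)$. In particular, isomorphism of graphs of treewidth at most $k$ can be decided in time $f(k)\cdot n$.*

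We work on the word RAM. The theorem also holds with labels on ordered cliques, so it covers colored graphs, directed graphs, and relational structures of bounded treewidth.

**Isomorphism on graphs of bounded treewidth.** Linear-time isomorphism tests are classical for trees [AHU74] and planar graphs [HW74], and one has been given for bounded genus [Kaw15]. For treewidth $k$, Bodlaender [Bod90] obtained time $O(n^{k+4.5})$. Fixed-parameter tractability was established more than twenty years later by Lokshtanov, Pilipczuk, Pilipczuk, and Saurabh [LPPS17], with time $2^{O(k^5\log k)}n^5$. Grohe, Neuen, Schweitzer, and Wiebking [GNSW20] improved the dependence on $k$, obtaining an isomorphism test with time $2^{k\,\mathrm{polylog}(k)}n^{O(1)}$. Elberfeld and Schweitzer [ES17] gave a canonization algorithm in logarithmic space.

To the best of our knowledge, no linear or near-linear bound was known for general fixed $k$. Our improvement concerns only the dependence on $n$; our function $f$ is very large.

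**Our contribution.** The algorithm of [LPPS17] builds an invariant tree decomposition from a starting point, and it tries all starting points. Even if each attempt took linear time, this would be quadratic. A colored cycle shows the difficulty: all starting points can look alike for a long time without being equivalent.

We try only a bounded number of starting points. Either local information suffices to halve the graph, or the following theorem applies.

**Theorem 1.2.** *For all $k,\Delta,c$ there are computable numbers $R$ and $M$ such that the following holds. Let $\Lambda$ be a connected labeled graph of treewidth at most $k$ and maximum degree at most $\Delta$. If $\Lambda$ has at most $c$ isomorphism types of rooted balls of radius $R$, then its automorphism group has at most $M$ orbits on $V(\Lambda)$.*

**Our techniques.** Our starting point is the work of Bertram, Haun, Jensen, and Korhonen [BHJK25] on dynamic kernelization. They keep an explicit *protrusion decomposition* [BFL+16], which consists of a root bag together with parts of bounded treewidth that have few neighbors in it. They obtain a graph of size linear in the root bag by replacing all these parts at once by small representatives. Because their decomposition is revised indefinitely, they make sure that its new constants never depend on its old ones.

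We apply this scheme to the isomorphism type instead of the optimum of a problem. Two of its components have to change. The decomposition of [BHJK25] depends on arbitrary choices of well-linked sets, so we construct an invariant one. Standard representatives also lose the symmetries of the parts they replace, so we construct representatives that keep them.

**Related work.** Improved graphs, clique separators, and leftmost minimum separators are used as in [LPPS17, ES17]. Reducing a graph until it becomes regular is the strategy of Hopcroft and Wong [HW74].

Theorem 1.2 is a graph analogue of the Morse–Hedlund theorem [MH38]. It is related to the ring structure of vertex-transitive graphs with small separations [DM11] and to local-to-global rigidity [dlST19]. Our proof is self-contained, but it borrows the trifurcation count of Burton and Keane [BK89] and the idea of extending isomorphisms of balls along paths from [dlST19].

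**Organization of the paper.** Section 2 sketches the proof, and Section 3 contains preliminaries. We construct the protrusion decomposition in Section 4 and the representatives in Section 5. Theorem 1.2 is proved in Section 6 and Theorem 1.1 in Section 7. Three implementation lemmas are proved in Appendix A.

## 2 Overview

Decomposing along clique separators reduces the problem to *$k$-atoms*. These are graphs of treewidth at most $k$ without clique separators, in which any two non-adjacent vertices can be separated by $k$ vertices. A *seed* is a vertex set that is not a clique.

**Shrinking an atom.** Suppose that we have an invariant seed $C$ of size at most $\varepsilon n$. We add to $C$ the leftmost minimum separators of all partitions of $C$ that can be separated by $k+1$ vertices. The resulting set $X$ has size $O_k(|C|)$, and every component of $G-X$ has $O_k(1)$ neighbors.

The neighborhood of each component is again a seed. This lets us decompose the component invariantly and determine its isomorphism type in linear time. We then replace it by a bounded-size graph with the same logical type and the same symmetries on its boundary, and record the isomorphism type in labels. The result is a $k$-atom for the same $k$, with at most $n/2$ vertices. The running times of the rounds therefore form a geometric series.

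**Finding a seed.** The vertices of high degree form a small invariant set. If this set is not a clique, it is our seed. Otherwise, deleting it leaves a connected graph of bounded degree, in which we compute the types of the balls of radius $R$. If there are many types, the rarest one gives a seed.

If there are few types, Theorem 1.2 shows that a bounded ball meets every orbit. It then suffices to try the starting points in that ball.

**Few local types.** Bounded treewidth gives a small separator somewhere. Since there are few types, the graph then locally falls into two long parts everywhere. It cannot locally fall into three long parts, since that would contradict the existence of large sets with few neighbors. So the graph is a thin tube around a closed walk.

An isomorphism between two balls can be carried along this tube until it covers all but a bounded number of vertices. There are boundedly many ways to add the missing vertices, and hence boundedly many orbits.

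## 3 Preliminaries

We assume $k\ge1$. The notation $O_k(\cdot)$ hides factors computable from $k$. We write $N(D)$ and $N[D]$ for the open and closed neighborhoods of a set $D$. A construction is *invariant* if it commutes with isomorphisms.

### 3.1 Graphs and separators

**Labeled graphs.** An *ordered clique* is a tuple of distinct, pairwise adjacent vertices. A *labeled graph* has a label on each ordered clique, and isomorphisms must preserve the labels.

A graph of treewidth at most $k$ has an acyclic orientation of out-degree at most $k$. Hence it has $O_k(n)$ ordered cliques, and adjacency and labels can be looked up in time $O_k(1)$.

The *code* of a labeled graph with a vertex order is the sorted list of its ordered cliques, written with positions and labels. A canonization algorithm gives isomorphic inputs the same code. Labels passed to an algorithm are integers of size $O_k(n)$. We bring composite labels to this form by replacing them with their lexicographic ranks, using radix sort [AHU74].

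**Separators.** An *$(A,B)$-separator* is a vertex set $S$ meeting all paths from $A$ to $B$; it may intersect $A\cup B$. Its *reach* is the set of vertices reachable from $A\setminus S$ in $G-S$. We use two standard facts (see [CFK+15]).

- **(S1)** There is a unique minimum $(A,B)$-separator whose reach $Z$ is contained in the reach of every minimum $(A,B)$-separator. It equals $N(Z)\cup(A\setminus Z)$. We call it *leftmost*.
- **(S2)** If $\mathsf{tw}(G)\le k$ and $Z\subseteq V(G)$, then $V(G)$ has a partition $(V_1,S,V_2)$ with $|S|\le k+1$, no edges between $V_1$ and $V_2$, and $|V_i\cap Z|\le\frac23|Z|$ for $i=1,2$.

A *clique separator* is a clique, possibly empty, whose deletion leaves a disconnected graph. A graph is *$k$-improved* if every two non-adjacent vertices are separated by at most $k$ other vertices. A *$k$-atom* is a $k$-improved graph of treewidth at most $k$ with no clique separator.

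### 3.2 Logic

We use monadic second-order logic (MSO) on unlabeled graphs. A fixed sentence can be evaluated in linear time on graphs of bounded treewidth [Bod96, Cou90].

The excluded minors for treewidth at most $k$ are computable from $k$ [Lag98]. Being a $k$-atom is therefore expressed by a computable MSO sentence. Let $q$ be its quantifier rank.

The *$q$-type* of a graph with a tuple of distinguished vertices is the set of sentences of rank at most $q$ that it satisfies. For tuples of bounded length, the number of $q$-types is computably bounded. Suppose that a subgraph meets the rest of a graph only in such a tuple. Replacing it by a graph of the same $q$-type preserves the $q$-type of the whole graph [CE12].

We also need a version of constant-delay enumeration [Bag06, KS13] with parameters.

**Lemma 3.1.** *Let $\varphi(\bar x,y)$ be an MSO formula, and let $G$ be a graph of treewidth at most $k$, possibly with a marked vertex set. After $O_{k,\varphi}(n)$ preprocessing time, given $\bar a$, we can list the vertices $y$ satisfying $\varphi(\bar a,y)$ in time $O_{k,\varphi}(1+\text{their number})$. The formula may refer to a linear order of $V(G)$ chosen by the preprocessing.*

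### 3.3 Canonization along a tree decomposition

Let $\mathcal T$ be a rooted tree decomposition of a labeled graph $G$. The *adhesion* of a node is the intersection of its bag with the bag of its parent. Its *torso* is the graph induced by its bag, with the adhesion of each child made a clique.

We write $\mathcal T_t$ for the decomposition below a node $t$. We write $G_t$ for the graph induced by the bags of $\mathcal T_t$, with the labels inside the adhesion of $t$ erased. The next lemma adapts the algorithm for trees [AHU74].

**Lemma 3.2.** *Let $\mathsf{tw}(G)\le k$, and let $\mathcal T$ have $O_k(n)$ nodes and adhesions of size $O_k(1)$. Suppose that the torsos of the non-root nodes belong to a class of treewidth $O_k(1)$ whose labeled graphs can be canonized in time $O_k(1)$ per vertex. Then each of the following can be done in time $O_k(n)$.*

1. *Compute invariant positive integers $\mathsf{rk}(t,\sigma)$, for each child $t$ of the root and each ordering $\sigma$ of its adhesion. We have $\mathsf{rk}(t,\sigma)=\mathsf{rk}(t',\sigma')$ exactly when some isomorphism $G_t\to G_{t'}$ maps $\sigma$ to $\sigma'$ and $\mathcal T_t$ to $\mathcal T_{t'}$.*
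2. *Extend a given order $<$ of the root bag to an order of $V(G)$ whose code depends only on the isomorphism type of $(G,\mathcal T,<)$.*
3. *If the torso of the root also belongs to the class, compute an order whose code depends only on the isomorphism type of $(G,\mathcal T)$.*

## 4 Invariant protrusion decompositions

In this section we turn a seed into a protrusion decomposition and classify its protrusions up to isomorphism.

### 4.1 The closure of a set

Let $\mathsf{tw}(G)\le k$ and $\emptyset\ne C\subseteq V(G)$. Consider the partitions $(A,B)$ of $C$ that have an $(A,B)$-separator of size at most $k+1$. The *closure* $\mathsf{cl}_G(C)$ is the union of $C$ and the leftmost minimum separators of all these partitions. It is invariant and MSO-definable.

**Lemma 4.1.** *There are computable $\alpha=\alpha(k)$ and $\gamma=\gamma(k)$ such that $X=\mathsf{cl}_G(C)$ has at most $\alpha|C|$ vertices, and every component of $G-X$ has at most $\gamma$ neighbors.*

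It is essential that $\gamma$ does not depend on $|C|$.

*Proof.* We first show that the closure has few vertices in any set with few neighbors.

**Claim 4.2.** *If $D\cap C=\emptyset$, then $|X\cap D|\le(k+1)3^{|N(D)|}$.*

*Proof of the claim.* Let $S$ and $S'$ be the leftmost separators of partitions $(A,B)$ and $(A',B')$, with reaches $Z$ and $Z'$. Suppose that $S,S'$ agree on $N(D)$ and that $Z,Z'$ agree on $N(D)$. It suffices to show $S\cap D=S'\cap D$.

Put
$$S''=(S\setminus D)\cup(S'\cap D),\qquad Z''=(Z\setminus D)\cup(Z'\cap D).$$
Every edge lies outside $D$ or inside $N[D]$, so $N(Z'')\subseteq S''$. Also $A\subseteq Z''\cup S''$ and $B\cap Z''=\emptyset$. Thus $S''$ is an $(A,B)$-separator whose reach is contained in $Z''$.

It follows that $|S\cap D|\le|S'\cap D|$, and equality holds by symmetry. So $S''$ is minimum, and (S1) gives $Z\cap D\subseteq Z'\cap D$. By symmetry, $Z$ and $Z'$ agree on $N[D]$. Therefore $S\cap D=N(Z)\cap D=N(Z')\cap D=S'\cap D$. ◁

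To bound $|X|$, take a binary tree decomposition of width $k$. For each vertex of $C$, mark one node containing it, and close the marked set under lowest common ancestors. At most $2|C|$ nodes are marked. Deleting them leaves at most $5|C|$ subtrees, each adjacent to at most two marked nodes.

The vertices outside the marked bags thus form at most $5|C|$ sets, each with at most $2k+2$ neighbors. By Claim 4.2, we can take $\alpha=(k+1)(2+5\cdot3^{2k+2})$.

Now let $D$ be a component of $G-X$. Suppose that there are $3k+6$ disjoint paths from $N(D)$ to $C$. Apply (S2) to the set of their ends in $C$, and distribute $S\cap C$ between the two sides. This gives a partition $(A,B)$ of $C$ with a separator of size at most $k+1$, such that at least $k+2$ paths end in each of $A$ and $B$.

The leftmost separator of $(A,B)$ lies in $X$, so it misses $D$. It also misses one path ending in $A$ and one ending in $B$. These paths and $D$ connect $A$ to $B$, a contradiction.

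By Menger's theorem, there is an $(N(D),C)$-separator $S$ of size at most $3k+5$. Its reach $Z$ is disjoint from $C$ and has $N(Z)\subseteq S$. Since $N(D)\subseteq S\cup(X\cap Z)$, Claim 4.2 lets us take $\gamma=3k+5+(k+1)3^{3k+5}$. ∎

### 4.2 Classifying the protrusions

We next record what is special about atoms.

**Lemma 4.3.** *Let $G$ be a $k$-atom and $X$ a seed. The neighborhood of every component of $G-X$ is a seed. For every $W\subseteq X$, at most $k^2|W|$ components have their neighborhood in $W$.*

*Proof.* Suppose that $N(D)$ is a clique for a component $D$. Then either it is a clique separator, or $X=N(D)$. Both are impossible.

For each component with its neighborhood in $W$, choose two non-adjacent neighbors. The chosen pairs are the edges of a minor of $G$ on $W$, so there are at most $k|W|$ of them. Each pair is chosen at most $k$ times, because $G$ is $k$-improved. ∎

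A *piece* is a graph with a tuple $\sigma$ of at most $\gamma$ distinct *boundary* vertices, subject to two conditions. The remaining vertices, called the *interior*, induce a non-empty connected graph. Every boundary vertex has a neighbor in the interior. Only the ordered cliques that meet the interior carry labels.

A connected set $D$ with at most $\gamma$ neighbors, together with an ordering $\sigma$ of $N(D)$, defines a piece $H(D,\sigma)$ on $N[D]$. We call this piece *proper* if the ambient graph is a $k$-atom and $N(D)$ is a seed.

Consider a proper piece with interior $D$. For each ordered pair $x,y$ of non-adjacent vertices of $N(D)$, take the leftmost minimum $(N(x)\cap D,\,N(y)\cap D)$-separator in $G[D]$. It is non-empty because $D$ is connected. It has at most $k$ vertices because $G$ is $k$-improved.

Let $C_D$ be the union of $N(D)$ and these separators, and define
$$\beta(D)=\mathsf{cl}_{G[N[D]]}(C_D).$$
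This set is preserved by isomorphisms of pieces, regardless of how the boundary is ordered. It intersects $D$, and its size is at most $b:=\alpha(\gamma+k\gamma^2)$.

Apply Lemma 4.1 in $G[N[D]]$, and Lemma 4.3 to the seed $(V(G)\setminus D)\cup\beta(D)$. They show that $G[D\setminus\beta(D)]$ has at most $k^2b$ components, and that each of them defines a proper piece.

**Lemma 4.4.** *Let $G$ be a labeled $k$-atom and $C$ a seed. In time $O_k(n)$ we can compute $X=\mathsf{cl}_G(C)$ and do each of the following.*

1. *Compute invariant positive integers $\mathsf{rk}(D,\sigma)$, for the components $D$ of $G-X$ and the orderings $\sigma$ of $N(D)$. Two of these integers are equal exactly when the corresponding pieces are isomorphic.*
2. *Extend a given order $<$ of $X$ to an order of $V(G)$ whose code depends only on the isomorphism type of $(G,X,<)$.*

*Proof.* Compute $X$ by Lemma 3.1. Build a tree decomposition with root bag $X$ and one child for each component of $G-X$. The node for a set $D$ has bag $\beta(D)$, and one child for each component of $G[D\setminus\beta(D)]$. Every non-root bag introduces a new vertex, so there are at most $n+1$ nodes.

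We represent $D$ by $N(D)$ and one vertex of $D$. The following are MSO-definable from these $O_k(1)$ parameters: the set $\beta(D)$, the least vertex of each child component, and the neighborhood of that component. By Lemma 3.1, each node takes time $O_k(1)$.

The non-root torsos have at most $b$ vertices and can be canonized by brute force. Every isomorphism of pieces preserves the decompositions below them. Lemma 3.2 now gives both statements. ∎

## 5 Replacing protrusions

The goal of this section is the following reduction.

**Lemma 5.1.** *There is a computable rational $\varepsilon=\varepsilon(k)>0$ such that the following holds. Given a labeled $k$-atom $G$ and a seed $C$ with $|C|\le\varepsilon n$, we can compute in time $O_k(n)$ a labeled $k$-atom $G'$ with at most $n/2$ vertices. From a canonical order of $G'$, we can compute in time $O_k(n)$ an order of $V(G)$ whose code depends only on the isomorphism type of $(G,C)$.*

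### 5.1 Preserving symmetries

The *group* of a piece $(H,\sigma)$ consists of the permutations $\pi$ of the boundary positions for which $(H,\sigma\circ\pi)\cong(H,\sigma)$, labels included. Its *class* is the pair of its $q$-type and its group. The number of classes is computably bounded.

Let $X$ be a vertex set of a labeled graph $G$ such that the components of $G-X$ define pieces. Number the isomorphism types of these pieces by positive integers $\mathsf{rk}(D,\sigma)$. For each $D$, let $\mathsf{rk}(D)=\min_\sigma\mathsf{rk}(D,\sigma)$, and choose an ordering $\sigma_D$ attaining the minimum.

Fix one piece, the *representative*, in each class that occurs. The *replacement* $G'$ is obtained by substituting for each $H(D,\sigma_D)$ the representative of its class. The labels are changed as follows.

- An ordered clique inside $X$ with label $\ell$ gets the label $(0,\ell)$.
- An ordered clique meeting the new interior of $D$, with label $\ell$ in the representative, gets the label $(\mathsf{rk}(D),\ell)$.

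**Lemma 5.2.** *Let $G_1'$ and $G_2'$ be replacements of $(G_1,X_1)$ and $(G_2,X_2)$ that use the same numbering and the same representatives. Every isomorphism $G_1'\to G_2'$ maps $X_1$ to $X_2$. A bijection $\psi\colon X_1\to X_2$ extends to an isomorphism $G_1\to G_2$ if and only if it extends to an isomorphism $G_1'\to G_2'$.*

*Proof.* The labels identify $X_i$ in $G_i'$. The components of $G_i'-X_i$ correspond to those of $G_i-X_i$ and have the same neighborhoods.

In either setting, $\psi$ extends exactly when it is an isomorphism on $X_1$ and the components can be matched so that $\psi$ extends over each matched pair $D_1,D_2$. In either setting, the condition on a pair is that $\mathsf{rk}(D_1)=\mathsf{rk}(D_2)$ and $\psi(\sigma_{D_1})=\sigma_{D_2}\circ\pi$ for some $\pi$ in the group of the piece. A piece and its representative have the same group. ∎

### 5.2 Small representatives

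Finiteness of the number of classes already bounds the size of the smallest representatives. We show that this bound is computable.

**Lemma 5.3.** *There is a computable $s=s(k)$ such that the class of every proper piece contains a piece with at most $s$ vertices.*

*Proof.* Let $s_0=0$ and $s_{i+1}=b(1+k^2s_i)$. Let $\mathcal K_i$ be the set of classes that contain a piece with at most $s_i$ vertices. For some $i$ not exceeding the number of classes, we have $\mathcal K_i=\mathcal K_{i+1}$.

We prove by induction on size that the class of every proper piece $H$ belongs to $\mathcal K_i$. Let $D$ be its interior. The components of $H-\beta(D)$ define at most $k^2b$ smaller proper pieces. By induction, their classes have representatives with at most $s_i$ vertices. Performing the replacement gives a piece $H'$ with at most $s_{i+1}$ vertices and the same $q$-type as $H$.

Every automorphism of $H$ that preserves the boundary as a set also preserves $\beta(D)$. By Lemma 5.2, the pieces $H$ and $H'$ therefore have the same group. So the class of $H$ belongs to $\mathcal K_{i+1}=\mathcal K_i$. ∎

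*Proof of Lemma 5.1.* Enumerate the pieces with at most $s$ vertices, up to renaming of labels, and take the first in each class as its representative. Set $\varepsilon=1/(2\alpha(1+k^2s))$.

Compute $X$ and the ranks by Lemma 4.4. The ranks determine the group of each piece, and its $q$-type is computed in time linear in its size. Let $G'$ be the replacement. It has the same $q$-type as $G$, so it is a $k$-atom. By Lemmas 4.1 and 4.3, it has at most $\alpha|C|(1+k^2s)\le n/2$ vertices.

Given a canonical order of $G'$, restrict it to $X$ and extend it to $V(G)$ by Lemma 4.4.

To verify the last assertion, let $(G_1,C_1)\cong(G_2,C_2)$. The ranks are invariant, so both inputs use the same numbering, and $G_1'\cong G_2'$ by Lemma 5.2. The canonical orders thus define an order-preserving isomorphism $G_1'\to G_2'$. Again by Lemma 5.2, its restriction to $X_1$ extends to an isomorphism $G_1\to G_2$. Lemma 4.4 then gives equal codes. ∎

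## 6 Graphs with few local types

This section proves Theorem 1.2. We assume $\Delta\ge2$. We write $d$ for distance in $\Lambda$, and $B(v,r)$ for the ball of radius $r$ around $v$, viewed as a labeled graph rooted at $v$. It has at most $\nu(r):=\Delta^{r+1}$ vertices.

Here, *bounded* means bounded by a computable function of $k,\Delta,c$. All radii introduced below are bounded independently of $R$, and we choose $R$ to exceed each of them by more than $c$. We may also assume that $|V(\Lambda)|$ exceeds any given bounded number, since otherwise there is nothing to prove.

### 6.1 The graph is a thin tube

We first show that every local pattern appears near every vertex.

**Claim 6.1.** *For all $u,v$ there is a vertex $v'$ with $d(v,v')\le c$ and $B(v',R-c)\cong B(u,R-c)$.*

*Proof of the claim.* As $r$ grows to $R$, the partition of the vertices by the type of $B(v,r)$ becomes finer, and it never has more than $c$ parts. So it is the same for $r$ and $r+1$, for some $r$ with $R-c\le r<R$.

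For this $r$, vertices in the same part have neighbors in the same parts. The quotient graph is connected and has at most $c$ vertices, and its walks lift to $\Lambda$ from any starting vertex. ◁

For $x<y$, the *annulus* $A(v;x,y)$ is the graph induced by $B(v,y)\setminus B(v,x)$. A component of it is *long* if it contains a vertex at distance $y$ from $v$. Such a component contains a path from distance $x+1$ to distance $y$. We call $v$ a *$(j,x,y)$-fork* if the annulus has at least $j$ long components.

If $d(v,v')\le c$ and $x+c<y-c$, then $A(v';x+c,y-c)$ is contained in $A(v;x,y)$. Each of the paths just mentioned contains a vertex at distance $y-c$ from $v'$. With Claim 6.1, this gives the following for $x+2c<y\le R-c$:

> **(F)** If some vertex is a $(j,x,y)$-fork, then every vertex is a $(j,x+c,y-c)$-fork.

**Claim 6.2.** *There is a computable function $h$, with $h(x)>x$, such that for bounded $x$ no vertex is a $(3,x,h(x))$-fork.*

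*Proof of the claim.* Put
$$x'=x+c,\qquad m=(2k+1)\nu(2x'),\qquad y'=(k+1)(\Delta m+1)+1,\qquad h(x)=y'+c.$$

We first find a connected set $A$ with $|N(A)|\le k+1$ and $m\le|A|<y'$. Root a tree decomposition of width $k$. For each node, delete its adhesion from the graph below it, and consider the resulting components. Choose a deepest node with such a component $A$ of size at least $m$. Deleting the bag of this node splits $A$ into at most $(k+1)\Delta$ components, each smaller than $m$. So $A$ is as required.

Greedily choose $k$ vertices of $A$ at distance more than $x'$ from $N(A)$ and more than $2x'$ from each other. Their balls of radius $x'$ are disjoint subsets of $A$.

If the claim fails, then by (F) each chosen vertex is a $(3,x',y')$-fork. Its annulus contains all of $N[A]$ outside its ball, and each long component meets $N(A)$. Thus each ball separates three vertices of $N(A)$ from one another in $\Lambda[N[A]]$.

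Contract the balls, and take a minimal subtree of the resulting graph that contains $N(A)$. This tree has at most $k+1$ leaves, but it has $k$ vertices of degree at least three. This is impossible. ◁

Define $F(x)=h(21x)+20x$.

**Claim 6.3.** *There is a bounded $\rho\ge1$ such that every vertex is a $(2,\rho,F(\rho))$-fork.*

*Proof of the claim.* Set $\delta_0=1$, $T_i=F(\delta_i+c)+c$, and $\delta_{i+1}=3T_i$. Apply (S2) to $V(\Lambda)$, obtaining $(V_1,S,V_2)$. For some $i\le(k+1)^2$, no two vertices of $S$ have their distance in $(\delta_i,3T_i]$. Write $\delta=\delta_i$ and $T=T_i$. Being at distance at most $\delta$ is an equivalence relation on $S$.

Call a vertex *far* if its distance from $S$ is at least $T$. Since $\Lambda$ is large, both $V_1$ and $V_2$ contain far vertices. Take a shortest path $P$ from a far vertex of $V_1$ to a far vertex of $V_2$, and let $z\in S$ lie on $P$.

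Every vertex of $P$ is within distance $T$ of $S$. For consecutive vertices of $P$, the nearest vertices of $S$ are at distance at most $2T+1\le3T$, so they are equivalent. Hence $S\cap V(P)\subseteq B(z,\delta)$.

Follow $P$ from each end until it first enters $B(z,\delta)$. One of these parts stays in $V_1$ and the other in $V_2$, and each contains a vertex at distance exactly $T$ from $z$. The annulus $A(z;\delta,T)$ is disjoint from $S$. So $z$ is a $(2,\delta,T)$-fork, and (F) gives the claim with $\rho=\delta+c$. ◁

Put $L=40\rho$.

**Claim 6.4.** *Let $Q$ be a shortest path of length $L$ with midpoint $v$. Every vertex of $B(v,10\rho)$ is within distance $\rho$ of $Q$.*

*Proof of the claim.* Suppose that $z_0\in B(v,10\rho)$ is not, and let $z_1,z_2$ be the ends of $Q$. The balls $B_i=B(z_i,\rho)$ are disjoint subsets of $B(v,21\rho)$. Put $y=h(21\rho)$ and $\Omega=B(v,y)$.

For each $i$, the other two balls lie in one component of $\Omega-B_i$. For $i=0$ they are joined by $Q$. For $i=1,2$ they are joined by a shortest $z_0$–$v$ path and one half of $Q$.

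The graph $\Omega-B_i$ is contained in $A(z_i;\rho,F(\rho))$. Each long component of this annulus contains a vertex at distance $y$ from $v$. By Claim 6.3, some component $K_i$ of $\Omega-B_i$ contains such a vertex and avoids the other two balls.

Each $K_i$ is a component of $\Omega-(B_0\cup B_1\cup B_2)$, and its neighborhood in $\Omega$ is a non-empty subset of $B_i$. So these three components are distinct. Then $v$ is a $(3,21\rho,y)$-fork, contradicting Claim 6.2. ◁

A walk is *straight* if each of its subwalks of length at most $L$ is a shortest path. For a two-way infinite straight walk $(v_i)$, Claim 6.4 and the triangle inequality give:

> **(T)** If $d(x,v_i)\le10\rho$, then $d(x,v_j)\le\rho$ for some $j$ with $|j-i|\le d(x,v_i)+\rho$.

### 6.2 Carrying isomorphisms along the tube

Consider pairs consisting of a vertex $v$ and an ordering of $B(v,L)$. For $L\le r\le R$, call two pairs *$r$-equivalent* if an isomorphism of their rooted $r$-balls maps one ordering to the other.

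There are at most $J:=c\cdot\nu(L)!$ equivalence classes, and they become finer as $r$ grows. Fix $r\le L+J$ for which $r$-equivalence and $(r+1)$-equivalence coincide.

A *germ at $v$* is an isomorphism $B(v,L)\to B(v',L)$ of rooted balls that extends to radius $r$. By the choice of $r$, it also extends to radius $r+1$. Restricting such an extension gives a germ at any neighbor of $v$. The two germs agree wherever both are defined.

We can therefore *transport* a germ along a straight walk $(v_i)$, in both directions. This gives germs $f_i$ at $v_i$ and a walk $v_i'=f_i(v_i)$. If $x\in B(v_t,L)$ for all $t$ between $i$ and $j$, then $f_i(x)=f_j(x)$. In particular, $v_j'=f_i(v_j)$ whenever $|j-i|\le L$. Germs preserve the distance from the root, so $(v_i')$ is straight.

**Claim 6.5.** *There is a two-way infinite straight walk.*

*Proof of the claim.* By König's lemma, it suffices to find arbitrarily long straight walks. Suppose that $v_0,\dots,v_N$ is a longest one. Its length is at least the diameter of $\Lambda$, so we may assume $N>L+J$.

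For each $i\ge L$, order $B(v_i,L)$ starting with $v_i,v_{i-1},\dots,v_{i-L}$. Two of these orderings are $r$-equivalent. So for some $i<j$, there is a germ at $v_i$ mapping $v_{i-t}$ to $v_{j-t}$ for all $0\le t\le L$.

Transport this germ along $v_{i-L},\dots,v_N$. The walk $v_0,\dots,v_j,v_{i+1}',\dots,v_N'$ is straight and has length $N+j-i>N$, a contradiction. ◁

A *return* of a two-way infinite straight walk is a pair $i<j$ with $j-i>3\rho$ and $d(v_i,v_j)\le3\rho$. Returns exist because $\Lambda$ is finite. Let $p$ be the minimum of $j-i$ over all returns of all such walks. Straightness gives $p>L$.

Fix a walk with the return $(0,p)$, and put
$$U=\bigcup_{0\le i<p}B(v_i,\rho).$$

**Claim 6.6.** *The set $V(\Lambda)\setminus U$ has bounded size.*

*Proof of the claim.* Both $v_{p-6\rho}$ and $v_{p+6\rho}$ are within distance $9\rho$ of $v_0$. By (T), they are within distance $\rho$ of vertices $v_{j^-}$ and $v_{j^+}$, respectively, with $|j^\pm|\le10\rho$.

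We have $j^-\le-6\rho$, since otherwise $(j^-,p-6\rho)$ would be a shorter return. Also $|j^+-j^-|\ge10\rho$, since $d(v_{p-6\rho},v_{p+6\rho})=12\rho$. Together these give $0\le j^+\le10\rho$. Symmetrically, $v_{-6\rho}$ is within distance $\rho$ of some $v_j$ with $p-10\rho\le j\le p$.

Let $I=[-6\rho,\,p+6\rho]$ and $U^+=\bigcup_{i\in I}B(v_i,\rho)$. We show that every neighbor $x$ of a vertex of $U^+$ belongs to $U^+$. By (T), $x\in B(v_j,\rho)$ for some $j$ within $3\rho$ of $I$. If $j\in I$, we are done.

If $j>p+6\rho$, then $d(x,v_{p+6\rho})\le4\rho$, and hence $d(x,v_{j^+})\le5\rho$. Applying (T) at $j^+$ places $x$ within distance $\rho$ of some $v_{j'}$ with $-6\rho\le j'\le16\rho$. So $x\in U^+$. The case $j<-6\rho$ is symmetric.

Since $\Lambda$ is connected, $U^+=V(\Lambda)$. Thus $U$ misses at most $(12\rho+2)\nu(\rho)$ vertices. ◁

**Claim 6.7.** *If $B(u,r)\cong B(v_0,r)$, then there is an isomorphism $\phi_u$ from $\Lambda[U]$ onto an induced labeled subgraph of $\Lambda$ that maps $v_0$ to $u$ and preserves degrees in $\Lambda$.*

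*Proof of the claim.* Transport a germ from $v_0$ to $u$, obtaining germs $f_i$ and a straight walk $(v_i')$. Let $0\le i,j<p$. By the minimality of $p$, each of the conditions $d(v_i,v_j)\le3\rho$ and $d(v_i',v_j')\le3\rho$ implies $|i-j|\le3\rho$. In that case $f_i$ and $f_j$ agree on $B(v_j,\rho)$.

Define $\phi_u=f_i$ on $B(v_i,\rho)$. By the preceding observation, this is well defined, and on every clique of $\Lambda[U]$ it agrees with a single germ. So it preserves edges and labels.

Suppose that $x\in B(v_i,\rho)$ and $y\in B(v_j,\rho)$ have equal or adjacent images. Then $d(v_i',v_j')\le2\rho+1\le3\rho$, so $\phi_u$ agrees with $f_i$ on both vertices. Hence $x$ and $y$ are themselves equal or adjacent, respectively. Degrees are preserved because $f_i$ is defined on $B(v_i,\rho+1)$. ◁

*Proof of Theorem 1.2.* Let $\partial U$ be the set of vertices of $U$ that have a neighbor outside $U$. It has bounded size by Claim 6.6.

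For $u$ as in Claim 6.7, the vertices of $\phi_u(U)$ with a neighbor outside $\phi_u(U)$ are exactly those of $\phi_u(\partial U)$, because $\phi_u$ preserves degrees. Hence the rooted graph $(\Lambda,u)$ arises from the fixed rooted graph $(\Lambda[U],v_0)$ by adding $|V(\Lambda)\setminus U|$ vertices. All new edges and newly labeled cliques lie among these vertices and $\partial U$.

Only boundedly many labels occur in $\Lambda$, since it has at most $c$ types of balls. So there are boundedly many ways to make the addition. Two vertices $u$ for which it is made in the same way lie in the same orbit.

These vertices $u$ therefore lie in boundedly many orbits. By Claim 6.1, every vertex is within distance $c$ of one of them. The total number of orbits is thus larger by a factor of at most $\nu(c)$. ∎

## 7 Assembling the algorithm

### 7.1 Atoms

**Lemma 7.1.** *Labeled $k$-atoms can be canonized in time $O_k(n)$.*

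*Proof.* Take $\varepsilon$ from Lemma 5.1, and set
$$\Delta=\lceil2k/\varepsilon\rceil,\qquad c_0=\lceil(\Delta+1)/\varepsilon\rceil,\qquad c=c_0\,(k+1)!.$$
Take $R$ and $M$ from Theorem 1.2 for $k,\Delta,c$.

If $n\le k+1$, we use brute force. Otherwise $G$ is not complete. Then $N[v]$ is a seed for every vertex $v$, since otherwise $N(v)$ would be a clique separator. Let $Y$ be the set of vertices of degree more than $\Delta$, so that $|Y|\le\varepsilon n$.

**Case 1: $Y$ is not a clique.** Apply Lemma 5.1 with $C=Y$ and recurse.

In the remaining cases $Y$ is a clique, so $|Y|\le k+1$ and $G-Y$ is connected. The *view* of $v\notin Y$ is the labeled subgraph of $G$ induced by $Y$ and the radius-$R$ ball of $v$ in $G-Y$, with $v$ and the set $Y$ marked. Views have $O_k(1)$ vertices. We canonize them by brute force and sort their codes, in total time $O_k(n)$.

**Case 2: there are more than $c_0$ types of views.** Let $Z$ be the set of vertices with the rarest type, breaking ties by the code. Then $C=N[Z]$ is an invariant seed of size at most $(\Delta+1)n/c_0\le\varepsilon n$. Apply Lemma 5.1 and recurse.

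**Case 3: there are at most $c_0$ types of views.** For the analysis, fix an order of $Y$. Let $\Lambda$ be $G-Y$ with new labels: the label of an ordered clique records every way of inserting vertices of $Y$ into it to obtain an ordered clique of $G$, together with the resulting label. Every automorphism of $\Lambda$ extends to an automorphism of $G$ that fixes $Y$ pointwise.

The graph $\Lambda$ has at most $c$ types of balls of radius $R$. By Theorem 1.2, it has at most $M$ orbits. Since $\Lambda$ is connected, every ball of radius $M$ in $\Lambda$ meets every orbit.

Choose any such ball. For each vertex $v$ in it, and each order of $\mathsf{cl}_G(N[v])$, compute an order of $V(G)$ by Lemma 4.4. Output an order with the least code.

There are $O_k(1)$ trials. They produce the same set of codes as trying every $v\notin Y$ would. This set is invariant, so the output is canonical.

The choice of the case is invariant, as are the seeds in Cases 1 and 2. Correctness follows by induction. The running time satisfies $T(n)\le T(n/2)+O_k(n)$, so it is $O_k(n)$. ∎

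### 7.2 General graphs

We use a linear-time version of the known invariant decomposition along clique separators [Lei93, ES17].

**Lemma 7.2.** *Let $j\le k+1$, and let $G$ have treewidth at most $k$ and no clique separator with fewer than $j$ vertices. In time $O_k(n)$ we can compute an invariant rooted tree decomposition of $G$ with $O(n)$ nodes. Its adhesions are cliques of size $j$, and its bags induce graphs with no clique separator of at most $j$ vertices.*

*Proof of Theorem 1.1.* Compute a tree decomposition of width at most $k$, or report that none exists [Bod96].

Add an edge between every two non-adjacent vertices that are joined by $k+1$ internally disjoint paths. Give all new ordered cliques a special label. Each such pair shares a bag, so the treewidth stays at most $k$, and Lemma 3.1 finds all these pairs in time $O_k(n)$.

A separator of size at most $k$ is not crossed by any new edge. The new graph is therefore $k$-improved. Its construction is invariant, and its labels determine the original graph, so it suffices to canonize it.

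Let $\mathcal C_j$ be the class of $k$-improved graphs of treewidth at most $k$ that have no clique separator with fewer than $j$ vertices. The graphs in $\mathcal C_{k+2}$ are $k$-atoms, so Lemma 7.1 canonizes them in linear time.

For a graph in $\mathcal C_j$, the torsos of the decomposition from Lemma 7.2 are induced subgraphs and belong to $\mathcal C_{j+1}$. By Lemma 3.2(3), linear-time canonization of $\mathcal C_{j+1}$ gives linear-time canonization of $\mathcal C_j$. After $k+2$ such steps we reach $\mathcal C_0$, which contains our graph. ∎

## 8 Conclusions

We showed that graphs of bounded treewidth can be canonized in linear time. We end with three questions.

**The dependence on $k$.** Our function $f$ is large because of the use of MSO types and the radii in Section 6. Is there an isomorphism test with running time $2^{k^{O(1)}}n$?

**Excluded minors.** Can $H$-minor-free graphs be canonized in linear time? Theorem 1.2 does not extend to them. Square grids on the Klein bottle can have a single type of ball and arbitrarily many orbits.

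**The dynamic setting.** The protrusion decomposition of [BHJK25] can be updated in amortized logarithmic time, but it is not invariant. Ours is invariant, but a single update can change its seed completely. Can isomorphism of two dynamic graphs of bounded treewidth be maintained in polylogarithmic time per update?

## A Missing proofs

### A.1 Proof of Lemma 3.1

In linear time, encode $G$ as a labeled binary tree in which the vertices of $G$ are represented by distinct nodes [Bod96, CE12]. The formula becomes a deterministic bottom-up automaton with state set $Q$. It reads the tree with marks at $\bar a$ and $y$.

We order the vertices by preorder, which is MSO-definable on the tree. By adding the previous answer as a parameter, it suffices to find one answer, or report that none exists, in constant time.

A *summary* of a subtree consists of its state without a mark for $y$, together with $|Q|$ slots. For each state obtainable by marking some $y$ in the subtree, one slot holds that state and one such witness $y$. A summary is computed from the summaries of the children in constant time. We precompute the summaries of all subtrees without parameter marks.

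For a query, close the parameter nodes and the root under lowest common ancestors [HT84]. It remains to move a summary, in constant time, up a path that has no parameter marks on it or in its side subtrees.

Call a summary without its witnesses a *configuration*. One step up the path does the following.

1. Update all states.
2. Among slots that now hold the same state, free all but the first.
3. Fill free slots with the missing states that are obtainable by placing $y$ at the new node or in its side subtree.

The new configuration and the newly written witnesses depend only on the node and the old configuration. Thus the pairs (node, configuration) form a forest of linear size, in which a step leads to the parent. The final configuration is found by a level ancestor query, which takes constant time after linear preprocessing [BF04].

The final witness in a slot is either its initial witness, or the one written by the last step that filled the slot. For each slot, precompute the forest of the steps that fill it, where each step points to the next such step above it. For every pair (node, configuration), also store the first such step above it.

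The depths in this forest give the number of such steps on the query path. One more level ancestor query finds the last of them. ∎

### A.2 Proof of Lemma 3.2

Process the non-root nodes in order of decreasing depth. For a node $t$ and an ordering $\sigma$ of its adhesion, label the torso of $t$ as follows. The label of an ordered clique $\tau$ records:

- its label in $G_t$, or that this label was erased, or that $\tau$ is not a clique of $G$;
- the sorted list of the ranks $\mathsf{rk}(t',\tau)$ of the children $t'$ whose adhesion is the vertex set of $\tau$;
- its position in $\sigma$, if $\tau$ is a single vertex of the adhesion.

The empty tuple also receives a label. Canonize these labeled torsos. Let $\mathsf{rk}(t,\sigma)$ be the lexicographic rank of the resulting code among the distinct codes at this depth.

By induction, two such torsos are isomorphic exactly when the corresponding triples $(G_t,\mathcal T_t,\sigma)$ are isomorphic. The set of codes at each depth is invariant, and hence so are the ranks. This proves (1).

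For (2), go down from the root. At each node, the order of the bag induces an ordering $\sigma$ of the adhesion of each child $t$. Sort the children by the positions of $\sigma$ and then by $\mathsf{rk}(t,\sigma)$. Order the bag of $t$ by the canonical order computed for $(t,\sigma)$. List the vertices as they first appear in the resulting depth-first traversal.

Children that tie contribute identical codes, so the output code depends only on the isomorphism type of $(G,\mathcal T,<)$. For (3), first label and canonize the torso of the root in the same way.

The bags have total size $O_k(n)$. One initial radix sort replaces the original labels by their ranks within each depth. All strings sorted at a given depth then have an alphabet and a total length linear in the size of that level, so they can be sorted in linear time [AHU74]. Before canonizing a torso, we similarly replace its labels by their ranks within that torso. The total time is $O_k(n)$. ∎

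### A.3 Proof of Lemma 7.2

Call a clique separator of size $j$ a *joint*. A *block* is a maximal vertex set in which no two vertices are separated by a joint. We show by induction on the number of joints that the inclusion graph between joints and blocks is a tree, that it forms a tree decomposition, and that the blocks induce graphs with no clique separator of size at most $j$. This is clear if there is no joint.

Let $S$ be a joint, and let $D_1,\dots,D_m$ be the components of $G-S$. Each of them has neighborhood $S$, since there is no smaller clique separator. Put $G_i=G[D_i\cup S]$. Because $S$ is a clique, every clique separator of $G_i$ is a clique separator of $G$.

Conversely, a joint $S'\ne S$ lies in exactly one $G_i$. It separates $G_i$, because all other components $D_l$ are attached to the non-empty clique $S\setminus S'$. It does not separate any other $G_l$, as it meets $G_l$ in a clique of size less than $j$. So the blocks of $G$ are exactly the blocks of the graphs $G_i$.

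The clique $S$ lies in exactly one block of each $G_i$. Indeed, if it lay in two, it would lie in a joint between them, but $S$ is not a joint of $G_i$. Joining the inductively obtained trees at a new node $S$ completes the induction.

The tree has $O(n)$ nodes, and all its leaves are blocks. Its center is therefore a single node, which we take as the root. The result is invariant.

To compute the tree, enumerate the $O_k(n)$ cliques of size $j$ and test by Lemma 3.1 which are joints. Then explore the tree from any joint.

- At a joint $S$, list the least vertex of each component $D$ of $G-S$.
- The corresponding block consists of $S$ and the vertices of $D$ that no joint $S'\ne S$ separates from $S\setminus S'$. List it by Lemma 3.1.
- Enumerate the joints inside this block, using the orientation of bounded out-degree.

Each block is listed once, in time linear in its size. The sizes of the blocks sum to $O_k(n)$. ∎
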